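\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathsf{C}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\newcommand{\inpro}[2]{\langle{#1},{#2}\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmnonum}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title[BL non-equivalence in amenable groups]{Bi-Lipschitz Non-Equivalence of Delone Sets in Amenable Groups}
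\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gromov asked when all Delone sets of a metric space are bi-Lipschitz (BL) equivalent. We settle this question for finitely generated groups. An infinite finitely generated group has this property exactly when it is virtually cyclic or non-amenable, and every other one contains continuously many pairwise BL non-equivalent Delone sets. The proof uses neither asymptotic cones nor a description of the quasi-isometries of the group. Differentiation is replaced by the harmonic projection of stationary forms, and the main new ingredient is an entropy estimate showing that a bi-Lipschitz map cannot align a suitable random pattern with a harmonic function.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A subset of a metric space is a \emph{Delone set} if distances between its points are bounded away from zero and the whole space lies within a bounded distance of it. A map $\phi$ between metric spaces is \emph{$L$-bi-Lipschitz} ($L$-BL) if
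\[
L^{-1}d(x,y)\le d(\phi(x),\phi(y))\le L\,d(x,y)\qquad\text{for all }x,y.
\]
Two Delone sets are \emph{BL equivalent} if there is such a bijection between them for some $L$. They are \emph{bounded displacement (BD) equivalent} if some bijection between them moves points by a bounded amount, and this implies BL equivalence.

Non-equivalence is much better understood for the second relation. It can be detected by comparing point counts with perimeters, as in the criterion of Laczkovich \cite{Laczk}. Frettl\"oh, Smilansky and Solomon \cite{FSS} used such a comparison to produce continuously many BD classes of mixed substitution tilings. All of their examples lie in one BL class, and they name BL non-equivalence as a motivation for their work and a source of open problems. We refer to \cite{SS} for a recent survey.

The basic problem is due to Gromov \cite{Gromov}: in which spaces are all Delone sets BL equivalent? Its most natural setting is a finitely generated group with a word metric. The answer is positive for groups that are virtually $\Z$. After work of Papasoglu \cite{Papasoglu} and Bogopolskii \cite{Bogopolskii}, Whyte showed that it is also positive whenever there are no F\o lner sets.

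\begin{thmnonum}\cite{Whyte}
Every quasi-isometry between non-amenable uniformly discrete spaces of bounded geometry is at bounded distance from a bijection.
\end{thmnonum}

This leaves the amenable groups, where negative answers have been found one family at a time. Burago and Kleiner \cite{BK} and McMullen \cite{McMullen} treated $\Z^d$ for $d\ge2$. Magazinov \cite{Magazinov} showed that there are continuously many classes in that case, and Cortez and Navas \cite{CN} found repetitive examples. Dymarz, Kelly, Li and Lukyanenko \cite{DKLL} treated nilpotent groups, see also \cite{Burago}. These arguments exploit the geometry of a Euclidean or Carnot asymptotic cone. Examples of exponential growth were found by Dymarz \cite{Dymarz} and by Genevois and Tessera \cite{GT} in certain lamplighter groups, and by Dymarz and Navas \cite{DN} in lattices of SOL and some related solvable groups. These rest on detailed descriptions of the quasi-isometries. Neither tool is available for a general amenable group.

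\subsection{Statement of Results}

We show that the two known reasons for a positive answer are the only ones.

\begin{thm}\label{thm:main}
Let $G$ be an infinite finitely generated group with a word metric.
\begin{itemize}
\item[(i)] If $G$ is virtually cyclic or non-amenable, then every Delone set in $G$ is BL equivalent to $G$.
\item[(ii)] Otherwise $G$ contains continuously many pairwise BL non-equivalent Delone sets.
\end{itemize}
\end{thm}

Part (i) is known, and the content of the theorem is part (ii). It applies, for instance, to all finitely generated solvable groups that are not virtually cyclic, to all groups of intermediate growth, and to all infinite finitely generated amenable groups that are simple or torsion. It also gives the answer for covering spaces.

\begin{cor}\label{cor:covers}
Let $X$ be a regular Riemannian cover of a closed manifold, connected and with infinite deck group $G$. All Delone sets in $X$ are BL equivalent if and only if $G$ is virtually cyclic or non-amenable. In every other case there are continuously many BL classes.
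\end{cor}

\noindent{\bf Remark.} The sets in Theorem \ref{thm:main}(ii) are in particular BD non-equivalent, and they remain so after applying any bi-Lipschitz self-maps of the ambient space, such as the scalings allowed in \cite{FSS}.\\

Let us describe the proof. Suppose that every $1$-dense subset $Y\subset G$ is $L$-BL equivalent to $G$. We take $Y$ to be random and stationary, and fix a random harmonic function $u$ on $G$. Pulling $u$ back by a bijection $G\to Y$ gives a closed form, and its harmonic part $Z$ defines an energy. When $G=\Z^2$ and $u$ is the first coordinate, this energy measures how much the bijection $Y\to G$ stretches vertical lines.

We combine two random sets by placing them on complementary regions. If the regions are slabs along the level sets of $u$, the density can be changed without raising the largest possible energy. If they are tubes along the gradient of $u$ and the two densities differ, that energy drops by a fixed amount. Alternating the two operations gives a contradiction. This scheme is modeled on the stretching argument of \cite{BK} and on the laminates of \cite{CFM}.

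Both operations require $|Z|^2$ to be uncorrelated with the regions. In $\Z^d$ this is automatic, because $Z$ is constant. In general $|Z|^2$ may fluctuate at every scale, and the bijection may try to match these fluctuations to the regions. We prevent this by choosing the scale of the regions at random on each cell of a suitable partition. Harmonic forms have zero entropy, and we prove in \S\ref{sec:labels} that a bi-Lipschitz map cannot make such random choices predictable from them.

The use of harmonic cocycles in the large-scale geometry of amenable groups goes back to Shalom \cite{Shalom}. The covariance argument in Lemma \ref{lem:dichotomy} follows Ozawa \cite{Ozawa}. Recording a map along a sparse connected set, as in \S\ref{sec:labels}, is an idea of Austin \cite{Austin} and of Kerr and Li \cite{KL}. The passage from one example to continuously many in \S\ref{sec:many} is in the spirit of \cite{Magazinov}.

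\section{Preliminaries and notations}\label{sec:prelim}

In \S\S\ref{sec:prelim}--\ref{sec:energy}, $G$ is an infinite finitely generated amenable group that is not virtually cyclic, and $e$ is its identity.

A \emph{step distribution} is a convolution power $m$ of a symmetric probability measure that has finite generating support and gives $e$ mass at least $1/2$. In every orthogonal representation $m$ acts as a positive self-adjoint contraction. The support $S$ of $m$ defines the word metric $d(x,y)=|x^{-1}y|$, with closed balls $B(x,R)$ and $B_R=B(e,R)$. We write $(X_t)$ for the $m$-random walk from $e$.

A \emph{form} is a function $\eta$ on $G\times S$, and $|\eta(x)|^2=\sum_s m(s)\eta(x,s)^2$. This defines the $\ell^2$ norm of a form. Functions multiply forms by $(\varphi\eta)(x,s)=\varphi(x)\eta(x,s)$. A form is \emph{closed} if it equals $\nabla H(x,s)=H(xs)-H(x)$ for some function $H$. We put $PH(x)=\sum_sm(s)H(xs)$, and call $H$ \emph{harmonic} if $PH=H$.

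A \emph{cocycle} for an orthogonal representation $\pi$ is a map $b$ with $b(xy)=b(x)+\pi(x)b(y)$. It is \emph{harmonic} if $\sum_sm(s)b(s)=0$. Its \emph{covariance} is the operator $\CC_b=\sum_sm(s)\,b(s)\otimes b(s)$.

We use four classical facts.
\begin{itemize}
\item[(F1)] For every step distribution there is a non-zero harmonic cocycle (\cite{Mok,KS}, see also \cite{Ozawa}).
\item[(F2)] Every closed form in $\ell^2$ is an $\ell^2$ limit of gradients of finitely supported functions \cite{CG}.
\item[(F3)] For every $\delta>0$ there is an equivariant function of an i.i.d.\ process on $G$ that partitions $G$ into \emph{tiles} of uniformly bounded diameter, so that for each $s\in S$ the points $e$ and $s$ lie in different tiles with probability at most $\delta$ \cite{OW}.
\item[(F4)] $\#B_R/R\to\infty$ as $R\to\infty$ \cite{WD}.
\end{itemize}
We call the partition in (F3) a \emph{$\delta$-smooth tiling} and denote the tile of $x$ by $T(x)$. Using further i.i.d.\ variables we mark a point $x_T$ in each tile $T$, and we may attach independent random data to the tiles.

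\subsection{Wide and narrow groups}

\begin{definition}
The group $G$ is \emph{wide} if for some step distribution there is a harmonic cocycle $b$ with $\tr\CC_b=1$ and $\norm{\CC_b}\le1/10$. Otherwise it is \emph{narrow}.
\end{definition}

\begin{lem}\label{lem:dichotomy}
Let $G$ be narrow and let $m$ be a step distribution. The values of any harmonic cocycle span a space of dimension at most $10$, and only finitely many irreducible representations admit a non-zero harmonic cocycle. Moreover, a finite index subgroup of $G$ maps onto $\Z$.
\end{lem}

\begin{proof}
Let $b\ne0$ be a harmonic cocycle, and restrict $\pi$ to the closed span $\mathcal H$ of $b(G)$, which is invariant. The projection of $b$ to an invariant subspace is a harmonic cocycle spanning that subspace. Since $b(X_t)$ is a martingale, $b$ is harmonic for $m^{*n}$, with covariance $n\CC_n$, where
\[
\CC_n=\frac1n\sum_{t<n}\E\,\pi(X_t)\CC_b\pi(X_t)^{-1}.
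\]
By the mean ergodic theorem, $\CC_n$ converges in the Hilbert--Schmidt norm to an operator $\CC_\infty$ commuting with $\pi$.

If $\pi$ has no non-zero finite-dimensional subrepresentation, then $\CC_\infty=0$. As $\tr\CC_n$ is constant, $G$ is wide. If $11\le\dim\mathcal H<\infty$, then $\ker\CC_\infty$ is an invariant subspace on which $\CC_b$ has trace zero. It is therefore orthogonal to $b(G)$, and so is trivial. Replacing $b$ by $\CC_\infty^{-1/2}b$ we get $\CC_n\to I$, and again $G$ is wide. Every cocycle with $\dim\mathcal H>10$ projects to one of these two cases, which proves the dimension bound.

A direct sum of non-zero cocycles in pairwise non-isomorphic irreducible representations spans the sum of these representations, so the second assertion follows.

Finally, (F1) now gives an isometric action of $G$ on a Euclidean space. It has no fixed point, because harmonic coboundaries vanish. The image of $G$ is thus an infinite finitely generated amenable linear group. By the Tits alternative it is virtually solvable, and so it virtually maps onto $\Z$.
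\end{proof}

Until the end of \S\ref{sec:energy} we assume that \emph{either $G$ is wide, or $G$ is narrow and maps onto $\Z$}, and we fix the following \emph{environment}.

In the wide case, fix $m$ and $b$ as in the definition. Let $\uu=(u_1,u_2,u_3)$ consist of three independent centered Gaussian processes on $G$ with covariance $\inpro{b(x)}{b(y)}$, and put $u=u_1$. In the narrow case, fix any $m$, and let $\uu=u$ be a deterministic multiple of a surjective homomorphism $G\to\Z$. In both cases the environment is $\nabla\uu$. It is stationary and has all moments, $u$ is harmonic, and we normalize so that $\E|\nabla u(e)|^2=1$.

We also fix $L\ge1$. The letter $C$ stands for constants that depend only on $G$, $m$, the law of the environment and $L$.

\subsection{Patterns and their models}

All random objects are defined on probability spaces with a measure-preserving action of $G$, and are equivariant. A \emph{field} is such a random function $F$ on $G$. We identify it with the random variable $F(e)$, and write $\norm F^2=\E F(e)^2$. Likewise $\norm\eta^2=\E|\eta(e)|^2$ for a random form, and $\norm{\cdot}_q$ denotes the $L^q$ norms. A \emph{potential} is a random function, defined up to an additive constant, whose increments are equivariant; $u$ is an example. A field $F$ is \emph{$\delta$-smooth} if $\PP(F(s)\ne F(e))\le\delta$ for all $s\in S$. It is then constant on $B_R$ with probability at least $1-\delta\,\#B_R$.

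\emph{Noise} means an i.i.d.\ process on $G$, independent of the environment. Each new construction uses fresh noise. Fix a maximal independent set $Y_{\min}$ of the Cayley graph that is a function of noise, for example by the random greedy algorithm. Every point is within distance $1$ of $Y_{\min}$, and $1/\#S\le\PP(e\in Y_{\min})\le1/2$.

\begin{definition}
A \emph{pattern} is a random set $Y$ with $Y_{\min}\subset Y\subset G$ that is a function of the environment and of noise, such that $\PP(e\in Y\mid\nabla\uu)$ is a constant $r$. We call $r$ its \emph{density}.
\end{definition}

An $L$-BL bijection $f$ from $G$ onto a $1$-dense set $Y$ defines a right action $y*g=f(f^{-1}(y)g)$ of $G$ on $Y$. We call $(Y,*)$ a \emph{chart}. It is determined by $Y$ and the elements $y^{-1}(y*s)\in B_L$ for $s\in S$. Charts therefore form a compact metrizable space, on which $G$ acts by left translations.

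\begin{definition}
A \emph{model} of a pattern $Y$ is a stationary coupling of the environment and the noise with a random chart whose underlying set is $Y$.
\end{definition}

Couplings of the environment and the noise with a random chart form a compact space. Its topology is the one in which we integrate products of an integrable function of the former and a continuous function of the latter. Suppose that $Y$ is almost surely $L$-BL equivalent to $G$. Choosing a chart measurably, averaging over F\o lner sets and passing to a limit, we see that $Y$ has a model. We will freely extend models by adding further random variables.

A model carries a second action, defined on the event $\{e\in Y\}$, which moves the origin to $e*g$. It is piecewise given by the first action, so it preserves the restriction of $\PP$. Write $\E_YF=\E[\one_{\{e\in Y\}}F]$, and define $\PP_Y$ similarly. For a function $H$ on $Y$ put
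\[
\nabla_*H(y,s)=H(y*s)-H(y),\qquad QH(y)=\sum_sm(s)H(y*s).
\]
Fields and forms on $Y$ are extended by zero when we take norms and inner products. Let $\tilde x$ be a point of $Y$ nearest to $x$, with ties broken by a fixed order on $S$, and set $\tilde H(x)=H(\tilde x)$.

\begin{lem}\label{lem:transfer}
In any model, let $\chi$ be a $\delta$-smooth field with values in $\{0,1\}$.
\begin{itemize}
\item[(i)] For a potential $H$ on $G$,
\[\norm{\nabla_*H-\chi\nabla_*u}\le C\norm{\nabla H-\chi\nabla u}+C\delta^{1/4}.\]
\item[(ii)] For a potential $H$ on $Y$, the potential $H'=\tilde H+\chi(u-\tilde u)$ satisfies
\[\norm{\nabla H'-\chi\nabla u}\le C\norm{\nabla_*H-\chi\nabla_*u}+C\delta^{1/4}.\]
In particular $\|\nabla\tilde H\|\le C\norm{\nabla_*H}$.
\end{itemize}
\end{lem}

\begin{proof}
The points $y$ and $y*s$ are joined by a path of length at most $L$. The points $\tilde x$ and $\widetilde{xs}$ are joined by a $*$-path of length at most $3L$. All of the paths relevant at $e$ lie in a fixed ball. When $\chi$ is constant on that ball, sum the increments of $H-\chi(e)u$ along them. This bounds the form on the left at $e$ by $C$ times the sum over the ball of the form on the right. Otherwise the same bound holds after adding $C$ times the sum of $|\nabla u|$ over the ball. This happens with probability at most $C\delta$, and $\norm{\nabla u}_4\le C$. Now use stationarity.
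\end{proof}

\subsection{The energy of a pattern}

In a model of $Y$ put
\[
\omega=\nabla_*u,\qquad v_n=Q^nu-u,\qquad \omega_n=\nabla_*Q^nu=\omega+\nabla_*v_n.
\]
Here $v_n$ is a field on $Y$, and $\norm{v_n}_4$ and $\norm{\omega_n}_4$ are bounded in terms of $n$, uniformly over models. Let $\nabla_*^\dagger$ be the adjoint of $\nabla_*$ acting on square-integrable fields. Then $\omega_n=(I-\frac12\nabla_*\nabla_*^\dagger)^n\omega$, and $\frac12\nabla_*^\dagger\nabla_*=I-Q$ lies between $0$ and $I$. So $\norm{\omega_n}$ decreases, and $\omega_n$ converges to the projection $Z$ of $\omega$ on $\ker\nabla_*^\dagger$. The form $Z$ is the gradient of a potential on $Y$ that is harmonic for $Q$, and
\begin{equation}\label{eq:Z}
\inpro{\omega_n}{Z}=\inpro\omega Z=\norm Z^2\le C,\qquad \inpro{\nabla_*H}Z=0
\end{equation}
for every square-integrable field $H$.

\begin{definition}
The \emph{energy} $\EE(Y)$ of a pattern of density $r$ is the supremum of $r\norm Z^2$ over its models.
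\end{definition}

In the narrow case the environment is deterministic and the noise is ergodic. The ergodic components of a model are then models, and it is enough to take the supremum over ergodic ones.

A \emph{divider} of proportion $p\in\{\frac14,\frac12\}$ is a $\{0,1\}$-valued field $\chi$, depending on the environment and on fresh noise, with $\PP(\chi(e)=1\mid\nabla\uu)=p$. Given patterns $Y_0,Y_1$ of densities $r_0,r_1$, their \emph{mixture} by $\chi$ is $Y=\{x\mid x\in Y_{\chi(x)}\}$. It is a pattern of density $r=(1-p)r_0+pr_1$.

\begin{lem}\label{lem:local}
Let $i\in\{0,1\}$ and suppose that $\EE(Y_i)<E$. For every large $n$ there is $\delta>0$ such that, for every $\delta$-smooth divider $\chi$ and every model of the mixture,
\[
r_i\,\E\big[\one_{\{e\in Y\}}|\omega_n(e)|^2\ \big|\ \chi(e)=i\big]\le E.
\]
\end{lem}

\begin{proof}
On the compact set of models of $Y_i$ the functions $r_i\norm{\omega_n}^2$ are continuous, and they decrease to a limit smaller than $E$. So for large $n$ they are smaller than $E$ on all models.

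Suppose that for such an $n$ the inequality fails along a sequence with $\delta\to0$. Condition on $\chi(e)=i$, and consider the joint law of the environment, the noise defining $Y_i$, and the chart. The conditioning does not change the law of the first two. The joint laws are asymptotically invariant, since $\chi$ is $\delta$-smooth. On any fixed ball, $Y$ agrees with $Y_i$ with probability tending to $1$. A limit point is therefore a model of $Y_i$ with $r_i\norm{\omega_n}^2\ge E$, which is a contradiction.
\end{proof}

\section{Slabs and tubes}\label{sec:dividers}

We need two types of dividers. For the first $\chi\nabla u$ is almost closed, and for the second it is far from closed.

\begin{definition}
Let $\chi$ be a $\delta$-smooth divider. It is a \emph{$\delta$-divider of slab type} if $p=1/4$ and there is a bounded field $H$ with $\norm{\nabla H-(\chi-\frac14)\nabla u}\le\delta$. It is a \emph{$\delta$-divider of tube type} if $p=1/2$ and $\norm{\nabla H-\chi\nabla u}\ge1/4$ for every potential $H$ on every extension of the probability space.
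\end{definition}

Slabs are easy to construct. Take $w>0$ and a $\delta'$-smooth tiling, and give the tiles independent uniform phases $\theta_T\in\R/\Z$. For $x\in T$ put $\vartheta(x)=\theta_T+(u(x)-u(x_T))/w$. Let $\Psi$ be a periodic primitive of $\one_{[0,1/4)}-\frac14$, and set
\[
\chi=\one_{[0,1/4)}(\vartheta),\qquad H=w\Psi(\vartheta).
\]
We call $\chi$ a \emph{basic slab divider}. On an edge $(x,s)$ inside a tile we have $\nabla H=(\chi-\frac14)\nabla u$ and $\nabla\chi=0$, unless $\vartheta$ crosses $0$ or $1/4$. Given the environment and the tiling, a crossing has probability at most $2|\nabla u(x,s)|/w$, and it causes an error of at most $|\nabla u(x,s)|$. So $\chi$ is a $\delta$-divider of slab type once $w$ is large and then $\delta'$ is small.

Tubes do not exist in $\Z$. They come from the next lemma, in which $\mathcal Z$ is the space of closed forms in $\ell^2$.

\begin{lem}\label{lem:bump}
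For every $\delta>0$ there is a deterministic finitely supported function $\varphi$ on $G$ with
\[
\norm\varphi_{\ell^2}=1,\qquad\norm{\nabla\varphi}_{\ell^2}\le\delta,\qquad\E\dist(\varphi\nabla u,\mathcal Z)^2\ge1/2.
\]
\end{lem}

\begin{proof}
All norms in this proof are $\ell^2$ norms unless marked otherwise. Let $\Delta=2(I-P)$, so that $\norm{\nabla g}=\|\Delta^{1/2}g\|$, and let
\[
Dg(x)=\sum_sm(s)\nabla u(x,s)\nabla g(x,s)=\sum_sm(s)\nabla u(x,s)g(xs).
\]
The second equality holds because $u$ is harmonic, and it shows that $D$ is antisymmetric. We have $\inpro{\varphi\nabla u}{\nabla g}=\inpro\varphi{Dg}$ and $\E\norm{\varphi\nabla u}^2=\norm\varphi^2$. So by (F2),
\begin{equation}\label{eq:dist}
\E\dist(\varphi\nabla u,\mathcal Z)^2=\norm\varphi^2-\E\|\Delta^{-1/2}D\varphi\|^2.
\end{equation}
The left side is continuous in $\varphi\in\ell^2$. It therefore suffices to find $\varphi\in\ell^2\smallsetminus\{0\}$ with $\norm{\nabla\varphi}/\norm\varphi$ arbitrarily small and $\E\|\Delta^{-1/2}D\varphi\|^2\le\frac15\norm\varphi^2$.

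\smallskip
\emph{The wide case.} By Cauchy--Schwarz,
\begin{equation}\label{eq:Dbound}
\E\norm{Dg}^2=\sum_x\Big\|\sum_sm(s)\nabla g(x,s)\,b(s)\Big\|^2\le\tfrac1{10}\norm{\nabla g}^2.
\end{equation}
For $\lambda>0$ let $\Pi=\one_{[0,\lambda]}(\Delta)$ and $\varphi=\Pi\one_{\{e\}}$. Then $\varphi\ne0$ by amenability, and $\norm{\nabla\varphi}^2\le\lambda\norm\varphi^2$. By \eqref{eq:Dbound},
\[
\E\|\Delta^{-1/2}(I-\Pi)D\varphi\|^2\le\lambda^{-1}\E\norm{D\varphi}^2\le\tfrac1{10}\norm\varphi^2.
\]
For $0<\lambda'<\lambda$ let $\Pi'=\Delta^{-1/2}\one_{[\lambda',\lambda]}(\Delta)$ and $\psi=\Pi'\one_{\{e\}}$, so that $\norm{\nabla\psi}\le\norm\varphi$. The operators $\Pi$ and $\Pi'$ are self-adjoint and commute with left translations. By stationarity and antisymmetry, $(\Pi'D\varphi)(x)$ has the same law as $-(\Pi D\psi)(x^{-1})$. Hence
\[
\E\norm{\Pi'D\varphi}^2=\E\norm{\Pi D\psi}^2\le\tfrac1{10}\norm\varphi^2.
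\]
Let $\lambda'\to0$ and add the two estimates.

\smallskip
\emph{The narrow case.} Now $D$ is deterministic. Fix $\kappa>0$ so small that $P_\kappa=P+\kappa D$ is the operator of a random walk, and put $N=I-P_\kappa$. Then $\inpro{Ng}g=\frac12\norm{\nabla g}^2$, and $N\Delta^{-1/2}$ extends to a bounded operator. We claim that it is not bounded below.

Suppose that $\norm{\nabla g}\le C_1\norm{Ng}$ for all $g\in\ell^2$. Let $F\ge0$ be a finitely supported unit vector, and for $\frac12\le\lambda<1$ let $U=\sum_j\lambda^jP_\kappa^jF$. Since $\lambda NU=F-(1-\lambda)U$, we have $\norm{NU}\le4$ and $\norm{\nabla U}\le4C_1$. Moreover
\begin{equation}\label{eq:green}
\inpro FU=a_\lambda+\tfrac\lambda2\norm{\nabla U}^2,\qquad\text{where }a_\lambda=(1-\lambda)\norm U^2.
\end{equation}
The image of the walk under $u$ has non-zero drift, so its Green function is bounded. The sum of $U$ over any coset of $\ker u$ is thus at most $C\norm F_{\ell^1}$. For a finite set $K\subset\ker u$, let $U'(x)$ be the average of $U$ over $xK$. Then $U'\le C\norm F_{\ell^1}/\#K$ and $\norm{U-U'}\le C_K\norm{\nabla U}$. Writing $\norm U^2=\inpro U{U-U'}+\inpro U{U'}$ and using $(1-\lambda)\norm U_{\ell^1}=\norm F_{\ell^1}$, we get
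\[
a_\lambda\le4C_1C_K\sqrt{(1-\lambda)a_\lambda}+C\norm F_{\ell^1}^2/\#K.
\]
As $G$ is not virtually cyclic, $\ker u$ is infinite, and so $a_\lambda\to0$ as $\lambda\to1$. Now \eqref{eq:green} gives $\sum_j\inpro F{P_\kappa^jF}\le8C_1^2$. This fails when $F$ is the normalized indicator of a sufficiently invariant F\o lner set, which proves the claim.

The operator $N\Delta^{-1/2}$ commutes with left translations. The algebra of such operators has a faithful finite trace, so its right invertible elements are invertible. It follows that the adjoint of $N\Delta^{-1/2}$ is not bounded below either. For every $\varepsilon>0$ there is then a unit vector $\varphi$ with $|\inpro\varphi{Ng}|\le\varepsilon\norm{\nabla g}$ for all $g\in\ell^2$. Taking $g=\varphi$ gives $\norm{\nabla\varphi}\le2\varepsilon$. Since $\kappa D=\frac12\Delta-N$, we conclude that $\|\Delta^{-1/2}D\varphi\|\le2\varepsilon/\kappa$.
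\end{proof}

For $\varphi$ as in the lemma and i.i.d.\ standard Gaussians $\xi_g$, let $\chi(x)$ be the indicator of the event $\sum_g\xi_g\varphi(g^{-1}x)>0$. We call $\chi$ a \emph{basic tube divider}. The Gaussian sums at neighboring points have correlation at least $1-C\delta^2$, so $\chi$ is $C\delta$-smooth.

We will need to let the choice of divider vary from place to place. A \emph{label field} is a field $\ell$ with values in $\{1,\dots,M\}$, depending on the environment and on fresh noise, such that $\ell(e)$ is uniform and independent of the environment.

\begin{lem}\label{lem:patch}
Let $\chi_1,\dots,\chi_M$ be built from independent noises. Assume that they are all basic slab dividers that are $\delta/2$-dividers of slab type, or all basic tube dividers that are $\delta/2$-smooth. For every sufficiently smooth label field $\ell$, the field $\chi(x)=\chi_{\ell(x)}(x)$ is a $\delta$-divider of the corresponding type.
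\end{lem}

\begin{proof}
The field $\chi$ is clearly a $\delta$-smooth divider. For slabs take $H(x)=H_{\ell(x)}(x)$. The edges on which $\ell$ is constant contribute at most $\delta^2/4$ to the squared error. The other edges contribute arbitrarily little, because the fields $H_i$ are bounded.

For tubes let $\eta=\nabla H-\chi\nabla u$, where $H$ is a potential with $\norm{\nabla H}<\infty$. Let $\mathcal A$ be the $\sigma$-algebra of the environment and $\ell$. The Gaussians $\xi^i_g$ used for the $\chi_i$ are orthonormal conditionally on $\mathcal A$. Bessel's inequality and stationarity give
\[
\norm\eta^2\ge\sum_i\sum_g\E\big|\E[\xi^i_g\eta(e)\mid\mathcal A]\big|^2=\sum_i\E\big\|\E[\xi^i_e\eta\mid\mathcal A]\big\|_{\ell^2}^2.
\]
The form $\E[\xi^i_e\nabla H\mid\mathcal A]$ is closed, and
\[
\E[\xi^i_e\chi(x)\mid\mathcal A]=(2\pi)^{-1/2}\varphi_i(x)\one_{\{\ell(x)=i\}}.
\]
So the $i$th term is at least $(2\pi)^{-1}$ times the integral of $\dist(\varphi_i\nabla u,\mathcal Z)^2$ over the event that $\ell\equiv i$ on the support of $\varphi_i$. For smooth $\ell$ this event is close to $\{\ell(e)=i\}$, which is independent of the environment. By Lemma \ref{lem:bump}, $\norm\eta^2$ is at least a number arbitrarily close to $1/(4\pi)$, and $1/(4\pi)>1/16$.
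\end{proof}

\section{Random labels cannot be read from a harmonic form}\label{sec:labels}

In this section $G$ is wide. A \emph{list} in a model is a field $\LL$ on $Y$, with values in the subsets of $\{1,\dots,M\}$, such that $\LL(y)$ is a Borel function of the values of $Z$ on $y*B_\rho$ for some fixed $\rho$.

\begin{prop}\label{prop:labels}
For every $\varepsilon>0$ and $k\in\N$ there is $M$ with the following property. There are arbitrarily smooth label fields $\ell$ with values in $\{1,\dots,M\}$ such that, in every model of every pattern,
\[
\PP_Y\big(\ell(e)\in\LL(e)\big)\le\varepsilon
\]
for every list with $\#\LL\le k$.
\end{prop}

Two points are essential: $M$ does not depend on the smoothness of $\ell$, and the pattern and the chart may depend on $\ell$ in any way. We begin with two lemmas. Shannon entropy is denoted by $\Ent$. A finite set $W$ runs through a \emph{F\o lner sequence} if $\#(WS\smallsetminus W)=o(\#W)$.

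\begin{lem}\label{lem:zero}
Let $\LL$ be a list. Conditionally on $e\in Y$, the entropy of $(\LL(e*g))_{g\in W}$ is $o(\#W)$ along any F\o lner sequence.
\end{lem}

\begin{proof}
The value $\LL(y)$ is a Borel function of a finite-dimensional vector of values of $Z$. Fix $\gamma>0$. Choose a compact subset of each level set of this function, so that together they carry all but $\gamma$ of the law of the vector.

Identify $Y$ with $G$ by $g\mapsto e*g$, and let $W'=WB_\rho$. By the maximum principle, the restriction of $Z$ to $W'\times S$ is determined linearly by the values of its potential on $W'S\smallsetminus W'$. So it lies in a fixed subspace of dimension $o(\#W)$. With probability at least $1-\gamma$ its squared norm is $O(\#W)$. In that case, for any fixed $\gamma'>0$, it lies within $\gamma'\sqrt{\#W}$ of one of $\exp(o(\#W))$ fixed vectors.

At each site of $W$, guess $\LL$ from this approximation by taking the nearest of the compact sets. If $\gamma'$ is small enough, the expected fraction of wrong guesses is at most $3\gamma$. Apply Fano's inequality and let $\gamma\to0$.
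\end{proof}

The second lemma says that $\uu$, observed along the random walk of the chart, behaves like a transient walk in $\R^3$.

\begin{lem}\label{lem:walk}
In any model let $(X_t)$ be an independent random walk, and put $U_t=\uu(e*X_t)-\uu(e)$. Then $\E_Y|U_t|^2\le Ct$. For all sufficiently large integers $w$,
\[
\sum_{j\ge0}\PP_Y\big(|U_{jw^2}|\le2w\big)\le C.
\]
\end{lem}

\begin{proof}
Put $v=Q\uu-\uu$. Expanding the square and using the symmetry of $m$ gives
\[
\E_Y|U_{t+1}|^2-\E_Y|U_t|^2=\E_Y|U_1|^2-2\sum_{j<t}\inpro{Q^jv}v\le\E_Y|U_1|^2,
\]
which proves the first assertion.

For the second, let $\phi(z)=(w^2+\norm z^2)^{-1/2}$ on the Hilbert space of $b$. Its Hessian is $-\phi^3I+3\phi^5z\otimes z$, and its third derivative is $O(\phi^4)$. The increments of $b(X_t)$ are bounded and centered, and their conditional covariance has trace $1$ and norm at most $1/10$. So for large $w$ Taylor's formula gives $P(\phi\circ b)\le\phi\circ b-\frac14(\phi\circ b)^3$. Hence $\sum_t\E\,\phi(b(X_t))^3\le4/w$. With $\mathsf k(z)=\exp(-|z|^2/2w^2)$, a Gaussian integral gives
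\begin{equation}\label{eq:transience}
\sum_t\E\,\mathsf k\big(\uu(X_t)-\uu(e)\big)=\sum_t\E\,w^3\phi(b(X_t))^3\le4w^2.
\end{equation}

Extend the model by an independent Gaussian vector $\zeta\in\R^3$ with covariance $w^{-2}I$ and an independent uniform phase $\theta$. Define the stationary field
\[
F(x)=\sqrt2\,\one_Y(x)\cos\big(\theta+\zeta\cdot(\uu(x)-\uu(e))\big).
\]
Then $\inpro{Q^tF}F=\E_Y\mathsf k(U_t)$, while $\sum_t\inpro{P^tF}F\le4w^2$ by \eqref{eq:transience}. For a square-integrable field $h$ on $Y$, the spectral theorem and Lemma \ref{lem:transfer} give
\[
\inpro Fh^2=\inpro F{\tilde h}^2\le4w^2\inpro{(I-P)\tilde h}{\tilde h}\le Cw^2\inpro{(I-Q)h}h.
\]
For $h=\sum_{t<N}Q^tF$ we have $\inpro{(I-Q)h}h\le\inpro Fh$. So $\sum_t\E_Y\mathsf k(U_t)\le Cw^2$. The terms are non-increasing because $0\le Q\le I$, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:labels}]
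Let $w$ be a large integer and $n=w^2$. Take a tiling that is sufficiently smooth in terms of $w$ and $\varepsilon$. Give each tile $T$ an independent uniform offset $\theta_T\in[0,1)^3$, and for $x\in G$ put
\[
c_T(x)=\big\lfloor\theta_T+(\uu(x)-\uu(x_T))/w\big\rfloor\in\Z^3.
\]
A \emph{cell} is a pair $(T,c)$ with $c\in\Z^3$, and the cell of $x$ is $(T(x),c_{T(x)}(x))$. Give the cells independent uniform labels in $\{1,\dots,M\}$, and let $\ell(x)$ be the label of the cell of $x$. This label field is as smooth as we wish if $w$ is large.

Suppose that in some model a list with $\#\LL\le k<M$ has $\PP_Y(\ell(e)\in\LL(e))>\varepsilon$. We show that $\log(M/k)$ is bounded in terms of $\varepsilon$. The constants $K_1,K_2,\dots$ below may depend on $\varepsilon$ and $C$, but not on $w$, $M$, the tiling or the model. The idea is to describe constraints on many labels, using a bounded number of bits for each.

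\smallskip
\emph{Step 1: many constraints near one point.} On $\{e\in Y\}$ put $T=T(e)$, $y_j=e*X_{jn}$ and $c_j=c_T(y_j)$ for $0\le j\le n$. By Lemma \ref{lem:walk} and stationarity,
\[
\E_Y|c_i-c_j|^2\le C|i-j|,\qquad\sum_i\PP_Y(c_i=c_j)\le C.
\]
Call $j\in\{1,\dots,n\}$ \emph{useful} if
\[
y_j\in T,\qquad\ell(y_j)\in\LL(y_j),\qquad|c_j-c_0|\le K_1w,\qquad\#\{i\mid c_i=c_j\}\le K_1.
\]
The first condition fails with small probability, by the choice of the tiling. The second has $\PP_Y$-measure greater than $\varepsilon$. So for large $K_1$ each $j$ is useful on a set of measure at least $\varepsilon/2$. It follows that on a set of measure at least $\varepsilon/4$ there are at least $\varepsilon n/4$ useful indices.

After increasing $K_1$, we also have $\sum_j|c_j-c_{j-1}|\le K_1n$ outside a set of measure $\varepsilon/8$. Call $e$ \emph{good} if $e\in Y$, this last inequality holds, and there is a set $I$ of at least $\varepsilon n/(4K_1)$ useful indices with distinct values $c_j$. By Fubini's theorem we can fix a realization of the walk for which
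\[
\PP(e\text{ is good})\ge\varepsilon/8.
\]
With this realization fixed, goodness is defined at every point by equivariance.

The \emph{certificate} of a good point consists of the sequence $(c_j-c_0)_j$ and the first admissible set $I$ in some fixed order. It takes at most $\exp(K_2n)$ values. The cells $(T,c_j)$ with $j\in I$ are \emph{certified} by the point, and the label of $(T,c_j)$ lies in $\LL(y_j)$. Put $R=(K_1+3)n$. Two good points certify disjoint sets of cells if they lie in different tiles, or if their values of $u$ differ by more than $2R$.

\smallskip
\emph{Step 2: passing quickly from one good point to the next.} Let
\[
\mu(x)=1+\sum_sm(s)\nabla u(x,s)^+.
\]
Consider the Markov chain $(V_t)$ on $G$ that moves from $x$ to $xs$ with probability $m(s)\nabla u(x,s)^+/\mu(x)$, and otherwise stays at $x$. It preserves the measure $\mu$, because $u$ is harmonic.

Along the chain $u$ never decreases. Almost surely every point has an edge along which $u$ increases. The increments of $u(V_t)$ form a stationary sequence under the law weighted by $\mu(e)$. By Birkhoff's theorem, $u(V_t)/t$ almost surely has a positive limit. So there is an integer $K_3$ such that, for $\tau=K_3n$ and all large $w$, the chain started at $e$ satisfies
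\[
\PP\big(u(V_\tau)-u(e)\le2R\big)\le\varepsilon/32.
\]

Let $\beta>0$ and $J\in\N$. Extend the model by starting at each $x$ a Poisson number, with mean $\beta\mu(x)/J$, of independent copies of the chain. Run each for $J\tau$ steps. The \emph{stations} of such a path are its positions at the times $0,\tau,\dots,(J-1)\tau$. Given the model, the expected number of stations at $x$ is $\beta\mu(x)$. Call a station \emph{selected} if the following hold:
\begin{itemize}
\item it is a good point;
\item $u$ increases by more than $2R$ during the next $\tau$ steps;
\item its tile contains no station of another path.
\end{itemize}
Selected stations are distinct points, and they certify disjoint sets of cells. By the Mecke formula for Poisson processes, and since $\mu\ge1$,
\begin{equation}\label{eq:selected}
\PP(e\text{ is selected})\ge\beta\Big(\frac\varepsilon8-\frac\varepsilon{32}-\beta\,\E\sum_{x\in T(e)}\mu(x)\Big)\ge\frac{\beta\varepsilon}{16}.
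\end{equation}
The last inequality holds once $\beta$ is small in terms of the tiling. Fix such a $\beta$. Then use (F4) to fix $J$ with $(4J+2)/\#B_J\le\beta$.

\smallskip
\emph{Step 3: a small connected set.} Let $W$ run through a F\o lner sequence of connected sets containing $e$. Such a sequence is obtained from any F\o lner sequence by passing to suitable components and translating. On $\{e\in Y\}$ put $f(g)=e*g$, and let $\Sigma$ be the set of $g\in W$ for which $f(g)$ is selected. By \eqref{eq:selected} and stationarity under the second action,
\begin{equation}\label{eq:Sigma}
\E_Y\#\Sigma\ge\beta\varepsilon\,\#W/16.
\end{equation}
We construct a connected set $\Gamma\supset\Sigma\cup\{e\}$.

Take a maximal subset of $W$ that contains $e$ and whose points are more than $2J$ apart. It has at most $\#(WB_J)/\#B_J$ points. Join them into a tree by geodesics of length at most $4J+1$. The resulting \emph{skeleton} has at most $(1+o(1))\beta\,\#W$ points, and all of $W$ is within $2J$ of it.

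Next consider a Poisson path $(V_t)$ with a selected station in $f(W)$. The points $f^{-1}(\tilde V_t)$ lie in a connected set of size at most $CJ\tau$. Add this set, together with a geodesic of length at most $2J$ joining it to the skeleton. The first of these points lies in $WB_{CJ\tau}$, so the expected number of such paths is at most $(1+o(1))C\beta\,\#W/J$. Let $\Gamma$ be the union of all these sets. For large $W$, \eqref{eq:Sigma} gives
\begin{equation}\label{eq:Gamma}
\E_Y\#\Gamma\le C\beta\tau\,\#W\le K_4n\,\E_Y\#\Sigma.
\end{equation}

\smallskip
\emph{Step 4: comparison of entropies.} Let $\mathcal D$ be trivial if $e\notin Y$. Otherwise let it consist of the following data:
\begin{itemize}
\item the set $\Gamma$, the restriction $f|_\Gamma$ and the subset $\Sigma\subset\Gamma$;
\item the certificates of the points of $f(\Sigma)$;
\item the lists $\LL(f(g))$ for $g\in WB_{n^2}$.
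\end{itemize}
The set $\Gamma$ is connected, $f$ is $L$-Lipschitz and $f(e)=e$. So for each $N$ there are at most $C^N$ triples $(\Gamma,f|_\Gamma,\Sigma)$ with $\#\Gamma=N$. By Lemma \ref{lem:zero} and \eqref{eq:Gamma},
\begin{equation}\label{eq:upper}
\Ent(\mathcal D)\le C\,\E_Y\#\Gamma+K_2n\,\E_Y\#\Sigma+o(\#W)\le K_5n\,\E_Y\#\Sigma+o(\#W).
\end{equation}

Now condition on the environment and on the tiling, with its marked points and offsets. The labels of the cells remain independent and uniform. A value of $\mathcal D$ then determines at least $\frac{\varepsilon n}{4K_1}\#\Sigma$ distinct certified cells. For each of them it also determines a set of size at most $k$ that must contain its label. The conditional probability of this value is therefore at most $(k/M)^{\varepsilon n\#\Sigma/(4K_1)}$. Conditioning does not increase entropy, so
\begin{equation}\label{eq:lower}
\Ent(\mathcal D)\ge\frac{\varepsilon n}{4K_1}\log(M/k)\,\E_Y\#\Sigma.
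\end{equation}
Combining \eqref{eq:Sigma}, \eqref{eq:upper} and \eqref{eq:lower} and letting $W$ grow, we obtain $\log(M/k)\le4K_1K_5/\varepsilon$. Any larger $M$ has the required property.
\end{proof}

\section{Lowering the energy}\label{sec:energy}

We return to both the wide and the narrow case. In the narrow case, all models in this section are taken to be ergodic. For $A>0$ let $Z_A(y,s)=Z(y,s)\one_{\{|Z(y)|\le A\}}$.

In a mixture, the part of $Y$ on which $\chi=1$ has relative density $pr_1/r$. We first show that the divider can be chosen so that this part carries the same share of $|Z_A|^2$, whatever the chart is.

\begin{prop}\label{prop:share}
Let $Y_0,Y_1$ be patterns, let $A$ be sufficiently large and let $\delta>0$. There is a $\delta$-divider $\chi$, of either prescribed type, such that every model of the mixture satisfies
\begin{equation}\label{eq:share}
\Big|\E_Y\Big[\Big(\chi-\frac{pr_1}r\Big)|Z_A|^2\Big]\Big|\le\delta.
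\end{equation}
\end{prop}

\begin{proof}
Put $a=|Z_A|^2/A^2$, so that $0\le a\le1$, and put $q=pr_1/r$. Let $\varepsilon>0$ be small and $k=\lceil\varepsilon^{-3}\rceil$. In the wide case take $M$ from Proposition \ref{prop:labels}. In the narrow case take $M=1$.

We choose integers $n_1<\dots<n_{M+1}$ and basic dividers $\chi_1,\dots,\chi_M$ alternately, beginning with a large $n_1$. Given $n_i$, let $\chi_i$ be $\varepsilon/(Mn_i)$-smooth and as required in Lemma \ref{lem:patch}. Let $Y^i$ be the mixture by $\chi_i$, and let $F_i=\one_{Y^i}(\chi_i-q)$. This is a function of the environment and of noise, and its conditional mean given the environment is zero. Since the noise is mixing, $P^tF_i\to0$ in $L^2$. So there is a bounded field $G_i$ with
\[
\norm{F_i-(I-P)G_i}\le\varepsilon/M.
\]
Choose $n_{i+1}>n_i$ with $\norm{G_i}_\infty n_{i+1}^{-1/2}\le\varepsilon/M$.

Finally take a $\delta'$-smooth label field $\ell$, given by Proposition \ref{prop:labels} in the wide case and constant in the narrow case. We require that Lemma \ref{lem:patch} applies, and that $\delta'n_i\le\varepsilon/M$ and $\delta'\norm{G_i}_\infty\le\varepsilon/M$ for all $i$. Put $\chi=\chi_\ell$. None of these choices depends on the model.

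In a model of the mixture, let
\[
\psi_i=\one_{\{\ell=i\}}(\chi_i-q),\qquad a_i=Q^{n_i}a-Q^{n_{i+1}}a.
\]
Then $\chi-q=\sum_i\psi_i$ and $a=(a-Q^{n_i}a)+a_i+Q^{n_{i+1}}a$. We estimate the pairing of $\psi_i$ with each of the three terms.

The field $\psi_i$ is bounded by $1$ and is $2\varepsilon/(Mn_i)$-smooth. Hence
\[
|\E_Y\psi_i(a-Q^{n_i}a)|\le\E_Y|\psi_i-Q^{n_i}\psi_i|\le C\varepsilon/M.
\]

Next let $h=Q^{n_{i+1}}a$. By the spectral theorem $\norm{\nabla_*h}\le n_{i+1}^{-1/2}$. Since $\one_Y\psi_i=\one_{\{\ell=i\}}F_i$, Lemma \ref{lem:transfer} gives
\begin{align*}
|\E_Y\psi_ih|=|\inpro{F_i}{\one_{\{\ell=i\}}\tilde h}|&\le\varepsilon/M+\norm{G_i}_\infty\|(I-P)(\one_{\{\ell=i\}}\tilde h)\|_1\\
&\le\varepsilon/M+\norm{G_i}_\infty\big(\delta'+Cn_{i+1}^{-1/2}\big)\le C\varepsilon/M.
\end{align*}
Summing over $i$, we find
\begin{equation}\label{eq:middle}
|\E_Y(\chi-q)a|\le C\varepsilon+\E_Y|a_{\ell(e)}(e)|.
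\end{equation}

In the wide case, note that $\sum_i\norm{a_i}^2\le\norm a^2\le1$ by the spectral theorem. So the set $\{i\mid|a_i(e)|>\varepsilon\}$ has more than $k$ elements only on a set of $\PP_Y$-measure at most $\varepsilon$. Let $\LL(e)$ be this set if it has at most $k$ elements, and let it be empty otherwise. This defines a list. By Proposition \ref{prop:labels}, the last term in \eqref{eq:middle} is at most $3\varepsilon$.

In the narrow case, the potential of $Z$ defines a harmonic cocycle for the second action, with values in $L^2(\PP_Y)$. By Lemma \ref{lem:dichotomy} these values span a space $\mathcal V$ of dimension at most $10$, whose irreducible components come from a fixed finite list. The sum of the squares of an orthonormal basis of $\mathcal V$ is invariant, hence constant by ergodicity. This gives $|Z|\le C$, so that $Z_A=Z$ for large $A$. Then $a$ lies in a quotient of $\mathcal V\otimes\mathcal V$, on which the eigenvalues of $Q$ belong to a fixed finite subset of $[0,1]$. Hence $\norm{a_1}\le\varepsilon$ if $n_1$ was chosen large enough, independently of the model.

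In both cases $|\E_Y(\chi-q)a|\le C\varepsilon$. Take $\varepsilon=\delta/(CA^2)$.
\end{proof}

\begin{prop}\label{prop:steps}
Let $Y_0,Y_1$ be patterns and let $E>0$.
\begin{itemize}
\item[(i)] If $\EE(Y_1)<E$, then for every $\varepsilon>0$ there is a pattern of density $\frac34r_0+\frac14r_1$ with energy at most $E+\varepsilon$.
\item[(ii)] If $\EE(Y_0)<E$, $\EE(Y_1)<E$ and $r_1-r_0\ge3/8$, then there is a pattern with energy at most $E-c$. Here $c>0$ depends only on $G$, $m$, the environment and $L$.
\end{itemize}
\end{prop}

\begin{proof}
Fix $n$ as in Lemma \ref{lem:local}, for $Y_1$ in (i) and for both patterns in (ii). Let $Y$ be the mixture by a divider from Proposition \ref{prop:share}, of slab type in (i) and of tube type in (ii). We write $o(1)$ for quantities that become arbitrarily small, uniformly over the models of $Y$, when $A$ is large and then $\delta$ is small.

We have $\PP_Y(|Z|>A)\le C/A^2$, and $\omega_n$ and $v_n$ are bounded in $L^4$. Hence
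\begin{equation}\label{eq:errors}
\|\omega_n\one_{\{|Z|>A\}}\|=o(1),\qquad\norm{\chi\nabla_*v_n-\nabla_*(\chi v_n)}=o(1).
\end{equation}

(i) Let $H$ be the field in the definition of slab type. By Lemma \ref{lem:transfer}(i) we have $\norm{\nabla_*(H+pu)-\chi\omega}=o(1)$. Together with \eqref{eq:Z} and \eqref{eq:errors}, this gives
\[
p\norm Z^2=\inpro{\chi\omega}Z+o(1)=\inpro{\chi\omega_n}{Z_A}+o(1).
\]
Lemma \ref{lem:local} gives $\norm{\chi\omega_n}^2\le pE/r_1$, and \eqref{eq:share} gives $\norm{\chi Z_A}^2\le pr_1\norm Z^2/r+o(1)$. By Cauchy--Schwarz,
\[
\norm Z^2\le\sqrt{E/r}\,\norm Z+o(1).
\]
Thus $r\norm Z^2\le E+o(1)$.

(ii) Let $r_\chi$ be the field that equals $r_i$ where $\chi=i$. Lemma \ref{lem:local} gives $\E_Yr_\chi|\omega_n|^2\le E$. The field $1/r_\chi$ is an affine function of $\chi$, and substituting $pr_1/r$ for $\chi$ in this function yields $1/r$. So \eqref{eq:share} gives $\E_Y|Z_A|^2/r_\chi=\norm{Z_A}^2/r+o(1)$. Also $\inpro{\omega_n}{Z_A}=\norm Z^2+o(1)$ by \eqref{eq:Z} and \eqref{eq:errors}. Since $r_\chi\le1$,
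\begin{align*}
\norm{r_\chi\omega_n-rZ_A}^2\le\E_Y\frac{|r_\chi\omega_n-rZ_A|^2}{r_\chi}&\le E-2r\norm Z^2+r\norm{Z_A}^2+o(1)\\
&=E-r\norm Z^2-r\norm{Z-Z_A}^2+o(1).
\end{align*}
Consequently
\begin{equation}\label{eq:deficit}
\norm{r_\chi\omega_n-rZ}^2\le2\big(E-r\norm Z^2\big)+o(1).
\end{equation}

On the other hand, write $Z=\nabla_*H_Z$, and define a potential on $Y$ by
\[
H=\frac{rH_Z-r_0u-r_\chi v_n}{r_1-r_0}.
\]
Since $r_\chi=r_0+(r_1-r_0)\chi$, it follows from \eqref{eq:errors} that
\[
\norm{\nabla_*H-\chi\omega}\le\tfrac83\norm{r_\chi\omega_n-rZ}+o(1).
\]
By Lemma \ref{lem:transfer}(ii) and the definition of tube type, the left side is at least $1/C-o(1)$. So \eqref{eq:deficit} bounds $E-r\norm Z^2$ from below by a positive constant, as required.
\end{proof}

\begin{thm}\label{thm:oneL}
Let $G$ be wide, or narrow and mapping onto $\Z$. For every $L\ge1$ there is a $1$-dense subset of $G$ that admits no $L$-BL bijection with $G$.
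\end{thm}

\begin{proof}
Otherwise every pattern has a model, and the infimum $E_*$ of the energies of all patterns is finite and non-negative. Let $c$ be as in Proposition \ref{prop:steps}(ii), and choose a pattern $Y_1$ with $\EE(Y_1)<E_*+c/4$.

Apply part (i) twice, with $Y_0=Y_{\min}$ and with $Y_0=G$. We obtain two patterns with energies smaller than $E_*+c/2$. Their densities differ by at least $\frac34\cdot\frac12=\frac38$. Part (ii) then yields a pattern with energy at most $E_*-c/2$, contradicting the definition of $E_*$.
\end{proof}

\section{Continuously many BL non-equivalent sets}\label{sec:many}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $G$ is non-amenable, apply Whyte's theorem to the inclusion of a Delone set in $G$. A bijective quasi-isometry between uniformly discrete spaces is bi-Lipschitz. If $G$ is virtually cyclic, order a Delone set according to its image under a quasi-isometry to $\Z$, breaking ties arbitrarily. The resulting enumeration by $\Z$ is a bijective quasi-isometry. This proves (i).

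For (ii), note that Delone sets in a finite index subgroup are Delone sets in $G$, and that the two word metrics are bi-Lipschitz equivalent on the subgroup. If $G$ is narrow, we may therefore use Lemma \ref{lem:dichotomy} to replace it by a subgroup that maps onto $\Z$. Whether this subgroup is wide or narrow, Theorem \ref{thm:oneL} applies to it.

For each $j\in\N$ let $Y_j$ be a $1$-dense set that is not $j$-BL equivalent to $G$. After a translation, $e\in Y_j$. We claim that there is $R_j\in\N$ such that
\begin{equation}\label{eq:obstruction}
\text{no $j$-BL map $\phi:Y_j\cap B_{R_j}\to G$ has image containing $B(\phi(e),R_j/j)$.}
\end{equation}
If not, take such maps for all radii, normalized by $\phi(e)=e$. A pointwise limit is a $j$-BL map $Y_j\to G$. It is onto, because the preimage of each $z$ stays in $B_{j|z|}$. This contradicts the choice of $Y_j$.

Choose points $x_j$ with $|x_j|\ge10jR_j$ and $|x_{j+1}|\ge10(j+1)|x_j|$. For $I\subset\N$, let $\Lambda_I$ agree with $x_jY_j$ on $B(x_j,R_j)$ for each $j\in I$, and with $G$ everywhere else. Each $\Lambda_I$ is a Delone set containing $e$.

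Suppose that $I\smallsetminus I'$ is infinite and that $\phi:\Lambda_I\to\Lambda_{I'}$ is an $L$-BL bijection. Take a large $j\in I\smallsetminus I'$ with $j\ge L$. The ball $B(\phi(x_j),R_j/j)$ lies in the annulus
\[
\{x\mid|x_j|/(3L)\le|x|\le3L|x_j|\},
\]
which meets no $B(x_i,R_i)$ with $i\ne j$. So this ball is contained in $\Lambda_{I'}$, and its preimage is contained in $B(x_j,R_j)$. The map $y\mapsto\phi(x_jy)$ then contradicts \eqref{eq:obstruction}.

Thus $\Lambda_I$ and $\Lambda_{I'}$ are BL non-equivalent whenever $I$ and $I'$ have infinite symmetric difference. There are continuously many subsets of $\N$ that pairwise have this property.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:covers}]
Every Delone set in $X$ is a uniformly discrete space of bounded geometry that is quasi-isometric to $G$. When $G$ is virtually cyclic or non-amenable, the proof of Theorem \ref{thm:main}(i) shows that it is BL equivalent to $G$. Otherwise, an orbit map $G\to X$ is a bi-Lipschitz embedding with relatively dense image. It carries the sets of Theorem \ref{thm:main}(ii) to pairwise BL non-equivalent Delone sets in $X$.
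\end{proof}

\end{document}
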